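# Shintani descent on Bun_G and the base change fundamental lemma for the stable Bernstein center

Claude

*Autonomous unpublished manuscript*

## Introduction

The foundations of twisted endoscopy laid down in [W] end with a conjecture, since proved in [LMW]: transfer commutes with the spherical Hecke algebras. What one wants is the same assertion at every level, with the spherical algebra replaced by the algebra of all functions on semisimple Langlands parameters. It says that the transfer of distributions realizes functoriality. Haines stated this conjecture in [Ha3] §6.2, assuming the local Langlands correspondence. Fargues and Scholze [FS] map the algebra in question to the Bernstein center, so the statement now makes sense for every group.

We prove it for unramified base change, the case that arises first in the study of Shimura varieties with bad reduction. Let $E/F$ be an unramified extension of $p$-adic fields and $G$ a quasi-split group over $F$. Let $z$ be a regular function on the semisimple parameters of $G$ over $E$, and let $bc(z)$ be its composite with restriction from $W_F$ to $W_E$.

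**Theorem.** *If $f'$ is a transfer to $G(F)$ of $f$ on $G(E)$, then $bc(z)*f'$ is a transfer of $z*f$.*

There is no condition on $p$, on the degree, or on the level of $f$. Equivalently, the lift defined by Shintani's character identity restricts Fargues–Scholze parameters from $W_F$ to $W_E$.

Results of this form are known for spherical algebras (Clozel [C], Labesse [Lab]), for centers of parahoric and depth zero principal series Hecke algebras (Haines [Ha1], [Ha2]), and for principal series blocks (Li [Li]). See [BI] and [J] for function fields. For $GL_N$ the theorem follows from [AC]. Feng [Fe2] treats cyclic extensions of degree $\ell$ with coefficients in characteristic $\ell$. Hansen [Han], using [HKW] and an idea of Fu [Fu], proves the analogue for transfer between inner forms, and we use his result.

The proof rests on a change of basis in $\mathbb Z^2$. A bundle on the Fargues–Fontaine curve of $E$, together with an isomorphism with its Galois conjugate, carries two commuting Frobenius structures. The same data define a bundle on the curve of $F$ with an automorphism. This is the device of Shintani [Sh], used by Kottwitz [Ko] for unit elements; Feng [Fe1] uses global shtukas for a related purpose. The new point is that the device still works when the isomorphism has poles, provided one modifies the bundle along infinitely many divisors. It then compares the excursion operators of the two fields. The comparison is exact on inertia. On Frobenius it is off by a rotation, which we compute by the trace formalism of [GKRV] and which turns out not to matter on stable characters.

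Section 1 states the theorem and reduces it to cuspidal functions. Section 2 proves the vanishing statement that disposes of the rotation. Section 3 constructs the descent with poles, and section 4 concludes. Ramified extensions and the other endoscopic data are not treated.

## 1. Transfer and the Bernstein center

### 1.1 Base change

Let $F$ be a finite extension of $\mathbb Q_p$, with Weil group $W_F$ and inertia group $I_F$. Let $\breve F$ be the completion of its maximal unramified extension, $\sigma$ the Frobenius, and $E\subset\breve F$ the extension of degree $n$. Let $G$ be a quasi-split connected reductive group over $F$. We write $\mathcal H(H)$ for the algebra of locally constant, compactly supported measures on a $p$-adic group $H$.

For $\delta\in G(E)$, put $N\delta=\delta\sigma(\delta)\cdots\sigma^{n-1}(\delta)$. We call $\delta$ strongly regular if $N\delta$ is so. We call it elliptic if moreover its $\sigma$-centralizer is anisotropic modulo the center of $G$. An element $f'\in\mathcal H(G(F))$ is a *transfer* of $f\in\mathcal H(G(E))$ if, for every strongly regular $\gamma\in G(F)$,

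$$(1)\qquad SO_\gamma(f')=\sum_\delta TO_\delta(f).$$

Here $\delta$ runs over the $\sigma$-conjugacy classes whose norm is conjugate to $\gamma$ over $\bar F$, and all the centralizers carry the same measure. This is the transfer attached to the principal endoscopic datum of the twisted space $G(E)\sigma$. It exists ([W] 2.4).

Let $I(G(F))$ be the coinvariants of $\mathcal H(G(F))$ under conjugation. Let $\tilde I$ be those of $\mathcal H(G(E))$ under $\sigma$-conjugation. An element of either space is zero if its strongly regular orbital integrals vanish ([Ka], [KR]). It is *cuspidal* if those at non-elliptic elements vanish, that is, if its proper constant terms vanish. The Bernstein center acts on these spaces and preserves cuspidality.

For a stable virtual character $\Theta$ of $G(F)$, define its lift by $\tilde\Theta(f)=\Theta(f')$. We use the following results of [A] and of [MW] chapter XI.

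(2) The stable tempered virtual characters are spanned by those induced from stable elliptic virtual characters of Levi subgroups. Two functions on which they all agree have the same stable orbital integrals.

(3) Lifting commutes with parabolic induction. The lift of a stable elliptic virtual character is an elliptic twisted virtual character.

(4) An elliptic twisted virtual character which vanishes on cuspidal functions is zero. The spaces of elliptic virtual characters, twisted or not, are graded by the cuspidal support.

### 1.2 Parameters

Write ${}^LG=\hat G\rtimes Q$, where $Q$ is a finite quotient of $W_F$. For $K=F$ or $E$, let $\mathcal Z_K$ be the ring of regular functions on the variety of semisimple parameters $W_K\to{}^LG$. By [FS] chapter IX, $\mathcal Z_K$ maps to the Bernstein center of $G(K)$. Every irreducible representation thus has a parameter, compatibly with parabolic induction ([FS] IX.7.3). These constructions use a prime $\ell\ne p$ and an isomorphism $\iota:\mathbb C\simeq\bar{\mathbb Q}_\ell$, but do not depend on them ([S2]).

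A virtual character *has parameter* $\lambda$ if all its constituents do. By [Han]:

(1) the part of parameter $\lambda$ of a stable virtual character is stable.

We put $\lambda_E=\lambda|_{W_E}$, and define $bc:\mathcal Z_E\to\mathcal Z_F$ by $bc(z)(\lambda)=z(\lambda_E)$.

### 1.3 The theorem

**Theorem.** *(i) Let $z\in\mathcal Z_E$, and let $f'$ be a transfer of $f\in\mathcal H(G(E))$. Then $bc(z)*f'$ is a transfer of $z*f$.*

*(ii) Let $\Theta$ be a stable tempered virtual character of $G(F)$ with parameter $\lambda$. Then $\tilde\Theta$ has parameter $\lambda_E$.*

### 1.4 Reduction to cuspidal functions

Fix a Frobenius element $w_0\in W_E$. Call $z\in\mathcal Z_E$ *special* if it has the form

$$(1)\qquad z(\psi)=a(\psi(w_0),\psi(w_1),\dots,\psi(w_m)),$$

where $w_1,\dots,w_m\in I_F$ and $a$ is a regular function on $({}^LG)^{m+1}$ invariant under conjugation by $\hat G$. The special elements form an algebra. Since $w_0$ and $I_F$ generate $W_E$, this algebra separates semisimple parameters (cf. [La] §11).

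**Proposition.** *Let $\Theta$ be a stable elliptic virtual character of $G(F)$ with parameter $\lambda$. Let $z$ be special, with $z(\lambda_E)=0$. There is an integer $k\ge1$ such that $\tilde\Theta(z^k*f)=0$ for all cuspidal $f$.*

We prove this in 4.1. Let us deduce the theorem from it.

Suppose first that $\Theta$ is elliptic. By 1.1(3) and (4), $\tilde\Theta$ is a finite sum of elliptic twisted virtual characters $\tilde\Theta_\psi$ with distinct parameters $\psi$. Let $\psi\ne\lambda_E$. Choose a special $z$ which vanishes at $\lambda_E$ and at the other parameters that occur, but not at $\psi$. The proposition shows that $\tilde\Theta_\psi$ vanishes on cuspidal functions, so it is zero. This is (ii) for elliptic $\Theta$.

The same holds for Levi subgroups. Assertion (ii) then follows from 1.1(2), 1.1(3) and 1.2(1).

Now let $f''$ be a transfer of $z*f$, and let $\Theta$ be as in (ii). Then
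$$\Theta(f'')=\tilde\Theta(z*f)=z(\lambda_E)\Theta(f')=\Theta(bc(z)*f').$$
By 1.1(2) and 1.2(1), this proves (i).

### 1.5 Descent of compact elements

Let $G(E)^c$ be the set of $\delta$ such that all eigenvalues of $Ad(N\delta)$ are units. It is open, closed and stable under $\sigma$-conjugation, and it contains the elliptic elements. A cuspidal $f$ therefore has the same image in $\tilde I$ as its restriction to $G(E)^c$.

Since $(\delta\sigma)^n=(N\delta)\sigma^n$, every $\delta\in G(E)^c$ is basic as an element of $G(\breve F)$. Fix representatives $b$ of the basic classes in $B(G)$, and let $G_b$ be the corresponding inner forms. Put
$$P_b=\{(\delta,g)\in G(E)^c\times G(\breve F)\ ;\ g^{-1}\delta\sigma(g)=b\}.$$
The groups $G(E)$ and $G_b(F)$ act on $P_b$ by $x(\delta,g)y=(x\delta\sigma(x)^{-1},xgy)$. The map $(\delta,g)\mapsto\delta$ is a $G_b(F)$-torsor over an open subset of $G(E)^c$. The map
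$$(\delta,g)\mapsto\gamma=g^{-1}(N\delta)g$$
is a $G(E)$-torsor over an open subset of $G_b(F)$. Indeed $g^{-1}\sigma^ng=(b\sigma)^n\gamma^{-1}$, so $\gamma$ determines $g$ up to left multiplication by $G(E)$. Openness and local sections come from Lang's theorem.

Let $f$ be supported in $G(E)^c$. Fix Haar measures, and choose a locally constant function with compact support on $\bigsqcup_bP_b$ whose integral along the $G_b(F)$-orbits is $f$. Integrating it along the $G(E)$-orbits gives an element
$$Sh(f)=(Sh_b(f))_b\in\bigoplus_bI(G_b(F)).$$
This construction makes sense over any $\mathbb Z[1/p]$-algebra.

If $\delta$ and $\gamma$ come from the same point of $P_b$, their centralizers are identified. By Fubini's theorem, $O_\gamma(Sh_b(f))=TO_\delta(f)$ when they are strongly regular. The other orbital integrals of $Sh(f)$ are zero. Comparing with 1.1(1), we obtain:

(1) if $f$ is cuspidal, so is $Sh(f)$, and $SO_\gamma(f')=\sum_bSO_\gamma(Sh_b(f))$ for every elliptic stable class $\gamma$.

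## 2. Hecke operators and elliptic characters

### 2.1 Recollections

In this section we work over $F$, with coefficients in $\bar{\mathbb Q}_\ell$. Let $\mathcal D=D_{lis}(Bun_G)$, and let $i_b$ be the inclusion of the stratum attached to $b\in B(G)$.

An object of $\mathcal D$ is ULA if and only if its stalks are admissible. If $B$ is compact and $A$ is ULA, then $R\mathrm{Hom}(B,A)$ is perfect; this holds over any coefficient ring ([FS] V.7, VII.7).

A representation $V$ of $\hat G$ defines a Hecke operator $T_V$, with adjoint $T_{V^*}$. It preserves compact objects and ULA objects ([FS] IX.2). Let $Z^1$ be the scheme of parameters and put
$$\mathcal A_V=(\mathcal O(Z^1)\otimes\mathrm{End}\,V)^{\hat G}.$$
By the spectral action ([FS] X.1), $\mathcal A_V$ acts on the functor $T_V$. Its central subalgebra $\mathcal Z_F$ acts through its usual action on $\mathcal D$.

For each component of $Bun_G$, take the Grothendieck group of compact ULA objects, tensored with $\bar{\mathbb Q}_\ell$. It has as basis the $i_{b!}\pi$ with $\pi$ irreducible. Let $\mathcal K$ be the product of these groups over all components. For $X\in\mathcal K$ and $b$ basic, let $\Theta_{X,b}$ be the virtual character of $i_b^*X$.

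Let $\varepsilon=(2\rho)(-1)$, where $2\rho$ is the sum of the positive roots of $G$. This element is central in ${}^LG$. We use the formula of [HKW] theorem 6.5.2 (see also [Han]).

(1) Let $V$ be irreducible. Let $b,b'$ be basic and such that $T_V$ carries the component of $b$ to that of $b'$. Let $\pi$ be a representation of $G_b(F)$ of finite length. At a strongly regular elliptic $\gamma\in G_{b'}(F)$, the character of $i_{b'}^*T_Vi_{b!}\pi$ is
$$\varepsilon_V\sum_\nu\dim(V_\nu)\,\Theta_\pi(\gamma_\nu).$$
Here $\varepsilon_V=\pm1$ is the action of $\varepsilon$ on $V$, $\nu$ runs over the weights, and each $\gamma_\nu\in G_b(F)$ is conjugate to $\gamma$ over $\bar F$.

### 2.2 Some linear forms

Let $b$ be basic, and let $h\in\mathcal H(G_b(F))$ be bi-invariant under an open pro-$p$ subgroup $J$. Then $h$ is an endomorphism of the compact object $B=i_{b!}\,\text{c-ind}_J^{G_b(F)}1$. For $u\in\mathcal A_V$ and $A$ ULA, put
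$$t_{V,u}(A,h)=\mathrm{tr}\big(u\circ T_V(h)\ \big|\ R\mathrm{Hom}(T_VB,A)\big).$$
This number depends only on the image of $h$ in $I(G_b(F))$, and it is additive in $A$. We extend it linearly to $X\in\mathcal K$ and $h\in\bigoplus_bI(G_b(F))$. For $V=1$ and $u=1$ it is $\sum_b\Theta_{X,b}(h_b)$.

Let $\lambda$ be a semisimple parameter. Its centralizer $S_\lambda\subset\hat G$ is reductive. An element $u\in\mathcal A_V$ defines a class function on $S_\lambda$:
$$\chi_u(s)=\mathrm{tr}(s\,u(\lambda)\mid V).$$

**Lemma.** *Every regular class function on $S_\lambda$ has the form $\chi_u$. Suppose that the maximal ideal $\mathfrak m\subset\mathcal Z_F$ of $\lambda$ acts nilpotently on $A$. Then $t_{V,u}(A,h)$ depends only on $\chi_u$, and does so linearly.*

Proof. The orbit of $\lambda$ in $Z^1$ is closed. Evaluation at $\lambda$ is therefore a surjection $\mathcal A_V\to\mathrm{End}_{S_\lambda}(V)$. Every irreducible representation of $S_\lambda$ occurs in some $V$, and the first assertion follows.

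Suppose that $u(\lambda)=0$. The non-leading coefficients of the characteristic polynomial of $u$ then lie in $\mathfrak m$. By the Cayley–Hamilton theorem, $u$ acts nilpotently on $\mathrm{Ext}^*(T_VB,A)$. It commutes with $T_V(h)$, so $t_{V,u}(A,h)=0$.

Thus $u\mapsto t_{V,u}(A,h)$ is a trace on the semisimple algebra $\mathrm{End}_{S_\lambda}(V)$. It is a linear combination of the traces on the multiplicity spaces. These traces are the coefficients of $\chi_u$ in the basis of irreducible characters of $S_\lambda$. To compare two pairs $(V,u)$ and $(V',u')$, apply this to $V\oplus V'$. □

For such $A$ we write $t_\chi(A,h)$. Let $\mathrm{tr}_V$ denote the character of $V$. By adjunction,

$$(1)\qquad t_{\chi\cdot\mathrm{tr}_V}(A,h)=t_\chi(T_{V^*}A,h).$$

### 2.3 Non-elliptic classes

**Lemma.** *Let $X\in\mathcal K$. Suppose that $\Theta_{X,b}$ vanishes on the strongly regular elliptic set for every basic $b$. Then $t_{V,u}(X,h)=0$ for all $V$, all $u\in\mathcal A_V$ and all cuspidal $h$.*

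Proof. Only finitely many components are involved. A virtual character which vanishes on the elliptic set is a combination of properly induced characters ([Ka], [BDK]). So we may assume that $X$ is of one of two types:

- $i_{b!}\mathrm{Ind}_P(\pi)$, with $b$ basic, $P$ a proper parabolic subgroup and $\pi$ irreducible;
- $i_{b!}\pi$, with $b$ non-basic and $\pi$ irreducible.

In both cases $\pi$ is a representation of an inner form of a proper Levi subgroup of $G$. Twist it by a one-parameter family of unramified characters, in a direction which does not come from $G$. This gives objects $X_y$, for $y\in\mathbb G_m$, with $X_1=X$. They are the specializations of an object which is ULA over $\bar{\mathbb Q}_\ell[y^{\pm1}]$. Hence $y\mapsto t_{V,u}(X_y,h)$ is a Laurent polynomial.

Let $\lambda_y$ be the parameter of $X_y$. By [FS] IX.7.2 and IX.7.3, its value on a Frobenius element moves along a non-central cocharacter. So the class of the projection of $\lambda_y$ to $\hat G_{ad}\rtimes Q$ takes each value only finitely often.

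Since $h$ is cuspidal, the irreducible representations on which it has non-zero trace lie in finitely many orbits under unramified twisting ([BDK] §3). Their parameters have only finitely many adjoint projections. For all but finitely many $y$, we can thus find $\zeta\in\mathcal Z_F$ which vanishes at these parameters and not at $\lambda_y$. All traces of $\zeta*h$ are zero, so $\zeta*h=0$ in $\bigoplus_bI(G_b(F))$ by [Ka]. Therefore
$$\zeta(\lambda_y)\,t_{V,u}(X_y,h)=t_{V,u}(X_y,\zeta*h)=0.$$
The Laurent polynomial is zero. □

### 2.4 Stable characters

Let $\Theta$ be a stable elliptic virtual character of $G(F)$ with parameter $\lambda$. For each component of $Bun_G$, choose an irreducible $V$ such that $T_V$ carries the neutral component to it. Define $X\in\mathcal K$ on that component by
$$X=\mathrm{tr}_V(\varepsilon)^{-1}\,T_V\,i_{1!}\Theta.$$
On each component, $X$ is a linear combination of objects on which $\mathcal Z_F$ acts through $\lambda$. Since $\Theta$ is stable, 2.1(1) gives:

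(1) for $b$ basic and $\gamma\in G_b(F)$ strongly regular elliptic, $\Theta_{X,b}(\gamma)$ is the value of $\Theta$ on the corresponding stable class.

**Proposition.** *Let $\chi$ be a regular class function on $S_\lambda$ with $\chi(\varepsilon)=0$. There is $k\ge1$ such that $t_{\chi^k}(X,h)=0$ for all cuspidal $h$.*

Proof. For a representation $V$ of $\hat G$, put $Y_V=T_{V^*}X-\mathrm{tr}_V(\varepsilon)X$. By lemma 2.3 with $u=1$, the non-basic stalks of $X$ contribute nothing to the elliptic characters of $T_{V^*}X$. By (1) and 2.1(1), the elliptic characters of $Y_V$ therefore vanish on all basic strata. Lemma 2.3 and 2.2(1) now give, for every class function $\chi'$,
$$t_{\chi'\cdot(\mathrm{tr}_V-\mathrm{tr}_V(\varepsilon))}(X,h)=t_{\chi'}(Y_V,h)=0.$$

The maximal ideals of the ring of class functions on $S_\lambda$ correspond to the semisimple classes. The only common zero of the functions $\mathrm{tr}_V-\mathrm{tr}_V(\varepsilon)$ is the class of $\varepsilon$. By the Nullstellensatz, a power of $\chi$ lies in the ideal they generate. □

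## 3. Shintani descent with poles

In this section the coefficient ring is $\Lambda=\mathcal O/\ell^j$. Here $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_\ell$ containing the square root of the order of the residue field of $F$. We use the six operations for v-stacks of [S1] and [GHW]. All stacks are over $\bar{\mathbb F}_p$.

### 3.1 Traces of Hecke kernels

Let $S$ be a perfectoid space of characteristic $p$. Let $Y_S$ be the usual covering of the Fargues–Fontaine curve of $F$, and $\varphi$ its Frobenius. The curves of $F$ and $E$ are $Y_S/\varphi^{\mathbb Z}$ and $Y_S/\varphi^{n\mathbb Z}$. Their spaces of divisors of degree one are
$$Div_F=\mathrm{Spd}\,\breve F/\varphi^{\mathbb Z},\qquad Div_E=\mathrm{Spd}\,\breve F/\varphi^{n\mathbb Z}.$$
For $K=F$ or $E$, let $Bun_K$ be the stack of $G$-bundles on the curve of $K$. Let $\theta$ denote the identity of $Bun_F$, or the automorphism $\varphi^*$ of $Bun_E$.

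Let $I$ be a finite set. Let $\mathcal M_K\to Div_K^I$ be the stack classifying a bundle $\mathcal E$ and a modification $\theta\mathcal E\dashrightarrow\mathcal E$ at the given divisors. A representation $V$ of $({}^LG)^I$ defines a Satake sheaf on the local Hecke stack. Call its pullback to $\mathcal M_K$ $\mathcal S_V$. It is supported on bounded modifications.

(1) The degree zero direct image with compact supports of $\mathcal S_V$ on $Div_K^I$ is the sheaf attached to a smooth representation $H_K(V)$ of $W_K^I$.

Proof. Let $\Delta$ be the diagonal of $Bun_K$. View $\Delta_!\Lambda$ as a sheaf on the stack of $(G\times G)$-bundles, and apply $T_V$ in the second variable. The result is the direct image with compact supports of the Satake sheaf from the global Hecke stack, that is, the kernel of $T_V$. By [FS] IX.2.3 it descends from $Div_K^I$ to the classifying stack of $W_K^I$. Pull it back along $(\theta,\mathrm{id})$, push it forward along $Bun_K\to*$, and apply base change. □

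We identify $H_K(V)$ with the stalk at a geometric point $\bar y$ of the diagonal of $(\mathrm{Spd}\,\breve F)^I$. By fusion, it is then functorial for $\hat G$-maps between restrictions to the diagonal.

We have $H_K(1)=H^0_c(In_K,\Lambda)$, where $In_K$ classifies the isomorphisms $\theta\mathcal E\simeq\mathcal E$. The stack $In_F$ has open substacks $[G_b(F)/G_b(F)]$ for $b$ basic, and $In_E$ has the open substack $[G(E)\sigma/G(E)]$. With coefficients in $\Lambda$, they give maps
$$\bigoplus_bI(G_b(F))\to H_F(1),\qquad \tilde I\to H_E(1).$$
We denote both by $h\mapsto[h]$.

Let $z$ be special, as in 1.4(1), with $a$ defined over $\mathcal O$. Put $I=\{0,\dots,m+1\}$ and $w=(w_0,\dots,w_m,1)\in W_E^I$. After multiplying $a$ by a constant, we can write
$$a(g_0,\dots,g_m)=\beta\big((g_0,\dots,g_m,1)\,\alpha\big).$$
Here $V=V_0\boxtimes V'$, with $V_0$ the factor indexed by $0$, and $\alpha:1\to V$ and $\beta:V\to1$ are $\hat G$-maps. Then

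$$(2)\qquad [z*f]=\beta\circ w\circ\alpha\,([f])\quad\text{in }H_E(1).$$

Indeed, $\beta\circ w\circ\alpha$ is by definition the excursion operator $z$ acting on $\Delta_!\Lambda$ in the second variable. On the open stratum where both bundles are trivial, $\Delta_!\Lambda$ is the regular representation of $G(E)$. There $z$ acts by convolution.

### 3.2 Rotation

Keep $V=V_0\boxtimes V'$. Consider the stack of chains $\mathcal E\dashrightarrow\mathcal E'\dashrightarrow\mathcal E$ on the curve of $F$, the first modification being at the leg $0$ and the second at the other legs. On bounded parts it is proper over $\mathcal M_F$. The direct image of the product of the two Satake sheaves is $\mathcal S_V$. The same holds for the opposite order of the legs.

Starting the chain at $\mathcal E'$ identifies these two stacks. We obtain an automorphism $r$ of $H_F(V)$ which commutes with $W_F^I$. Where the legs are distinct, $r$ comes from an automorphism of $\mathcal M_F$. It keeps the meromorphic automorphism $\gamma$ of $\mathcal E$, and moves the lattice of $\mathcal E$ at the leg $0$ by $\gamma$ or by $\gamma^{-1}$, according to the direction of rotation.

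To compute $r$ we use categorical traces, as in [GKRV]. The Künneth formula holds for $Bun_F$ ([FS] V.5.1). So $D(Bun_F,\Lambda)$ is self-dual, and the trace of a functor with kernel $\mathcal N$ is $R\Gamma_c(\Delta^*\mathcal N)$. Thus $H_F(V)=H^0\mathrm{Tr}(T_V)$. We recall three formal properties of traces.

(1) A compact object $B$ and a map $e:B\to TB$ have a class $[B,e]\in H^0\mathrm{Tr}(T)$, natural in $T$. For $B$ and $h$ as in 2.2, $[B,h]=[h]$.

(2) Let $B,B'$ be compact, with maps $e_1:B\to T_1B'$ and $e_2:B'\to T_2B$. The cyclic isomorphism $\mathrm{Tr}(T_1T_2)\simeq\mathrm{Tr}(T_2T_1)$ sends $[B,T_1(e_2)e_1]$ to $[B',T_2(e_1)e_2]$. On kernels, it is induced by the rotation of chains.

(3) For $A$ ULA, the functor $R\mathrm{Hom}(-,A)$ sends compact objects to perfect complexes. It induces a linear form $L_A$ on $H_F(1)$ with $L_A[B,e]=\mathrm{tr}(e\mid R\mathrm{Hom}(B,A))$.

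**Lemma.** *Let $\eta=\pm1$, and let $a,w,\alpha,\beta$ be as in 3.1. There are a representation $V_1$ of $\hat G$ and an element $u\in\mathcal A_{V_1}$, defined over $\mathcal O$, such that*
$$L_A\big(\beta\circ r^\eta\circ w\circ\alpha\,([h])\big)=t_{V_1,u}(A,h)$$
*for all $j$, $A$ and $h$. There is a sign $\eta'$, depending only on $\eta$, such that for every semisimple $\lambda$ and $s\in S_\lambda$,*
$$\chi_u(s)=a\big(\varepsilon s^{\eta'}\lambda(w_0),\lambda(w_1),\dots,\lambda(w_m)\big).$$

Proof. We may assume that $\varepsilon$ acts on $V_0$ and on $V'$ by scalars. These scalars are equal, for otherwise $\alpha=0$.

For one value of $\eta$, $r^\eta$ is the cyclic isomorphism for $T_1=T_{V'}$ and $T_2=T_{V_0}$, followed by the geometric identification of $T_2T_1$ with $T_1T_2$. This identification differs from the commutativity constraint of the Satake category by $-1$ when both factors are odd ([FS] VI.9). The discrepancy is therefore $\varepsilon_{V_0}$.

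Apply (2) with $B'=T_{V_0}B$, with $e_2$ the identity, and with $e_1=(w\alpha)_B\circ h$. Then apply $\beta$. We find the class $[T_{V_0}B,u\circ T_{V_0}(h)]$, where $u$ is $\varepsilon_{V_0}$ times the composite
$$V_0\xrightarrow{\,1\otimes w\alpha\,}V_0\otimes V'\otimes V_0\xrightarrow{\,\beta\otimes1\,}V_0 .$$
With (3), this gives the first formula for $V_1=V_0$.

Write $\lambda(w)\alpha=\sum_ix_i\otimes x_i'$ in $V_0\otimes V'$. Then $u(\lambda)v=\varepsilon_{V_0}\sum_i\beta(v\otimes x_i')x_i$. Hence
$$\chi_u(s)=\sum_i\beta(\varepsilon sx_i\otimes x_i'),$$
which is the second formula with $\eta'=1$.

For the other value of $\eta$, exchange the roles of $V_0$ and $V'$. Since $\beta$ is invariant, letting $s$ act on $V'$ amounts to letting $s^{-1}$ act on $V_0$. □

### 3.3 The descent isomorphism

A point $(y_i)$ of $(\mathrm{Spd}\,\breve F)^I(S)$ defines a divisor $D=\sum_iy_i$ on $Y_S$. Put $D_k=\varphi^{-k}(D)$. Let $U\subset(\mathrm{Spd}\,\breve F)^I$ be the open subspace where the $D_k$, for $k\in\mathbb Z$, are pairwise disjoint. It contains the diagonal. It also contains the locus $U_0$ where the legs have distinct images in $Div_F$.

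**Proposition.** *Over $U$ there is an isomorphism $Sh:\mathcal M_E\simeq\mathcal M_F$ which commutes with the maps to the local Hecke stack at $D$. On trivial modifications it is an isomorphism $In_E\simeq In_F$ independent of the legs. The induced map $H_E(1)\to H_F(1)$ sends $[f]$ to $[Sh(f)]$ when $f$ is supported in $G(E)^c$.*

Proof. A point of $\mathcal M_E$ is a triple $(\mathcal E,\Psi,\Phi)$. Here $\mathcal E$ is a $G$-bundle on $Y_S$, $\Psi$ is a $\varphi^n$-linear automorphism, and $\Phi$ is a $\varphi$-linear automorphism which commutes with $\Psi$ and is meromorphic along the $D_k$ with $n\mid k$.

Let $L_k$ be the completion of $\mathcal E$ along $D_k$, viewed as a lattice in its restriction to the punctured formal neighbourhood. We have
$$\Psi L_k=L_{k+n}\ \text{ for all }k,\qquad \Phi L_{k-1}=L_k\ \text{ if }n\nmid k.$$
The image of the point in the local Hecke stack is the pair $(\Phi L_{-1},L_0)$.

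Put
$$\gamma=\Phi^n\Psi^{-1},\qquad L'_k=\Phi^kL_0\quad(k\in\mathbb Z).$$
The $D_k$ are disjoint and form a locally finite family. By Beauville–Laszlo gluing ([SW] 5.2.9, 19.1), there is a $G$-bundle $\mathcal E'$ on $Y_S$ which equals $\mathcal E$ outside the $D_k$ and has the lattices $L'_k$.

The map $\Phi$ has no pole on $\mathcal E'$. So $(\mathcal E',\Phi)$ is a bundle on the curve of $F$, and $\gamma$ is an automorphism of it, meromorphic along the image of $D$. This is a point of $\mathcal M_F$. Its image in the local Hecke stack is $(\gamma L'_0,L'_0)$. We have $L'_0=L_0$ and
$$\gamma L'_0=\Phi^nL_{-n}=\Phi L_{-1},$$
so the two images coincide.

Conversely, given $(\mathcal E',\Phi,\gamma)$, put $\Psi=\Phi^n\gamma^{-1}$, and $L_{k+cn}=\Psi^cL'_k$ for $0\le k<n$ and $c\in\mathbb Z$. Gluing gives the inverse map.

If the modification is trivial, then $\mathcal E'=\mathcal E$. On the trivial bundle we have $\Psi=\sigma^n$ and $\Phi=\delta\sigma$ with $\delta\in G(E)$, so $\gamma=N\delta$. Thus $Sh$ restricts to the open embedding
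$$[G(E)^c\sigma/G(E)]\to\bigsqcup_b[G_b(F)/G_b(F)]$$
defined by the torsors $P_b$ of 1.5. The last assertion follows. □

### 3.4 Comparison of the Weil group actions

The sheaves $\mathcal S_V$ for $E$ and $F$ come from the same sheaf on the local Hecke stack over $U$. Proposition 3.3 therefore identifies, over $U$, the sheaves attached to $H_E(V)$ and $H_F(V)$. At $\bar y$ we get an isomorphism $Sh:H_E(V)\simeq H_F(V)$ which commutes with $\alpha$ and $\beta$.

**Lemma.** *The map $Sh$ commutes with $I_F^I$. There is a sign $\eta$, independent of $V$ and $j$, such that*
$$Sh\circ w=r^\eta\circ w\circ Sh$$
*for every $w=(w_0,\dots,w_m,1)$ with $w_1,\dots,w_m\in I_F$.*

Proof. For a finite extension $L$ of $\breve F$, the diamond $(\mathrm{Spd}\,L)^I$ is connected ([S1] theorem 19.5). It remains so after removing the inverse images of the partial diagonals of $Div_F^I$, because cohomology with supports in them vanishes in degrees less than $2$ (proof of [FS] VI.9.3). Hence the inverse images of $U_0$ and $U$ in $(\mathrm{Spd}\,L)^I$ are connected.

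It follows that a morphism, over $U$ or over $U_0$, between the sheaves attached to two smooth representations of $I_F^I$ comes from a unique equivariant map. This proves the first assertion. It also allows us to check the second over $U_0$.

There, each leg has its own family of lattices. The action of $w_0$, modulo inertia, is the descent datum obtained by replacing $y_0$ with $\varphi^{\mp n}(y_0)$. This does not change the image of the leg in $Div_E$ or in $Div_F$, but it changes $Sh$.

Replace $y_0$ by $\varphi^{-n}(y_0)$. Along the translates of $y_0$, the lattices $L'_k$ become
$$L''_k=\Phi^{k-n}L_n=\Phi^{k-n}\Psi L_0=\gamma^{-1}L'_k.$$
The lattices at the other legs do not change. So the two maps $Sh$ differ by the automorphism of $\mathcal M_F$ that defines $r^{\pm1}$.

It remains to compare the identifications of the points of the local Hecke stack at $y_0$. The descent datum of $E$ uses $\Psi$, that of $F$ uses $\Phi^n$, and the rotation uses $\gamma^{-1}$. Since $\Psi=\Phi^n\gamma^{-1}$, they are compatible, and so are the induced isomorphisms of the sheaves $\mathcal S_V$. □

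### 3.5 Descent of an excursion operator

We combine 3.1(2), lemma 3.4 and lemma 3.2.

**Corollary.** *Let $z$ be special, with $a$ as in 3.1. There is a pair $(V_1,u)$, defined over $\mathcal O$, with the following properties.*

*(i) For all $j$, all ULA objects $A$ of $D(Bun_F,\Lambda)$, and all $f$ supported in $G(E)^c$,*
$$L_A\big(Sh[z*f]\big)=t_{V_1,u}(A,Sh(f)).$$

*(ii) For every semisimple $\lambda$ and $s\in S_\lambda$,*
$$\chi_u(s)=a\big(\varepsilon s^{\eta'}\lambda(w_0),\lambda(w_1),\dots,\lambda(w_m)\big),$$
*where the sign $\eta'$ does not depend on $z$.*

**Remark.** Take $G=\mathbb G_m$ and $n=1$. The points of $In_F$ are the pairs $(d,\gamma)\in\mathbb Z\times F^\times$, and $Sh(d,\gamma)=(d+\mathrm{val}(\gamma),\gamma)$. Conjugation by $Sh$ turns translation by a uniformizer into the same translation followed by the Hecke operator $d\mapsto d+1$. This Hecke operator is the factor $s$ in (ii).

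## 4. End of the proof

### 4.1 Proof of proposition 1.4

Let $\Theta$, $\lambda$ and $z$ be as in that proposition.

We first choose $\ell$ and $\iota$, as 1.2 permits. We require that the central characters of the cuspidal supports of the constituents of $\Theta$ take values in the $\ell$-adic units. Apart from roots of unity, this concerns finitely many non-zero complex numbers, so such a choice exists. These constituents are then integral ([DHKM] corollary 1.6).

Let $X\in\mathcal K$ be attached to $\Theta$ as in 2.4. On each component, $X$ is a linear combination of objects which have ULA models over $\mathcal O$, for $\mathcal O$ large enough.

Let $f$ be cuspidal and supported in $G(E)^c$. By 1.5(1), 2.4(1) and Weyl's integration formula,

$$(1)\qquad\tilde\Theta(f)=\sum_b\Theta_{X,b}(Sh_b(f)).$$

Write $z$ as in 1.4(1), and put
$$\chi(s)=a\big(\varepsilon s^{\eta'}\lambda(w_0),\lambda(w_1),\dots,\lambda(w_m)\big).$$
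This is a regular class function on $S_\lambda$. Since $\varepsilon^2=1$, we have $\chi(\varepsilon)=z(\lambda_E)=0$. Let $k$ be the integer given by proposition 2.4.

The element $z^k$ is special, with function $a^k$. After scaling, corollary 3.5 attaches to it a pair $(V_1,u)$ with $\chi_u=\chi^k$.

Let $f$ be cuspidal. By 1.5 we may assume that it is supported in $G(E)^c$. The function $z^k*f$ is cuspidal too, so it has the same image in $\tilde I$ as its restriction $f_1$ to $G(E)^c$. Enlarge $\mathcal O$ and multiply $f$ by a power of $\ell$, so that $f$ is defined over $\mathcal O$ and this last equality holds over $\mathcal O$.

Let $A$ be a ULA object over $\mathcal O$. By proposition 3.3 and corollary 3.5, the equality
$$\sum_b\Theta_{A,b}(Sh_b(f_1))=t_{V_1,u}(A,Sh(f))$$
holds modulo $\ell^j$ for every $j$. It therefore holds in $\mathcal O$, and by linearity it holds for $X$. With (1) applied to $f_1$, we obtain
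$$\tilde\Theta(z^k*f)=\tilde\Theta(f_1)=t_{\chi^k}(X,Sh(f)).$$
Since $Sh(f)$ is cuspidal, the right side is zero by proposition 2.4. This proves proposition 1.4, and with it theorem 1.3. □

### 4.2 Test functions

Let $V$ be a representation of the $L$-group of $G$ over $E$. The function
$$z_V(\psi)=\mathrm{tr}\big(\psi(w_0)\mid V^{\psi(I_F)}\big)$$
belongs to $\mathcal Z_E$. For a compact open subgroup $J\subset G(E)$, let $e_J$ be the normalized Haar measure of $J$. Up to a power of $p$, the test functions proposed in [Ha3] for Shimura varieties are the products $z_V*e_J$ for suitable $V$.

**Corollary.** *Let $J$ be any compact open subgroup of $G(E)$, and let $e'$ be a transfer of $e_J$. Then $bc(z_V)*e'$ is a transfer of $z_V*e_J$. In particular, if $\Theta$ is a stable tempered virtual character of $G(F)$ with parameter $\lambda$, then*
$$\tilde\Theta(z_V*e_J)=\mathrm{tr}\big(\lambda(w_0)\mid V^{\lambda(I_F)}\big)\,\Theta(e').$$

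This is theorem 1.3 for $z=z_V$ and $f=e_J$.
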